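\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Fn}{\mathrm{Fn}}
\newcommand{\Set}{\mathcal{S}\mathrm{et}}
\newcommand{\sSet}{s\mathcal{S}\mathrm{et}}
\newcommand{\rest}{{\upharpoonright}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\numberwithin{equation}{section}

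\title{Non-Trivial Automorphisms in All Cohen Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E35, 06E05, 03G30, 03H05, 54D40}
\keywords{Automorphisms of $\cP(\omega)/\Fin$, Cohen forcing, filter quotient construction, ultrapowers, triposes}

\begin{document}

\begin{abstract}
An automorphism of $\cP(\omega)/\Fin$ is \emph{trivial} if it is induced by a bijection between cofinite sets. Whether there are any others is independent of ZFC, and the Cohen models have long been a test case. Shelah and Stepr\=ans found non-trivial automorphisms after adding $\aleph_2$ Cohen reals to a model of the continuum hypothesis. Brian and Dow recently reached every number of Cohen reals below $\aleph_\omega$, and larger numbers under further hypotheses on the ground model.

We settle the problem in general: every Cohen extension of every model of ZFC has a nowhere trivial automorphism, and one Cohen real suffices. It comes from an automorphism of a filter quotient of the category of families of sets, which changes the Cohen real at a non-standard position. The construction also applies to $\cP(\lambda)/[\lambda]^{<\mu}$ for all infinite $\mu\leq\lambda$, and to the Hechler model. As a consequence, it is consistent that inequivalent triposes over the category of sets have equivalent toposes, and it is independent of ZFC whether the ultrapower of the category of sets determines the ultrafilter.
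\end{abstract}

\maketitle

\section{Introduction}

\subsection{From Permutations to Automorphisms}
A bijection between two cofinite subsets of $\omega$ induces an automorphism of the Boolean algebra $\cP(\omega)/\Fin$, or dually an autohomeomorphism of $\beta\omega\setminus\omega$. Such automorphisms are called \emph{trivial}, and there are only $\fc=2^{\aleph_0}$ of them. Rudin showed that the continuum hypothesis (CH) yields $2^\fc$ automorphisms \cite{Rud56}. In the opposite direction, Shelah constructed a model in which all automorphisms are trivial \cite{She82}, and the same conclusion was later drawn from forcing axioms \cite{SS88,Vel93}. These results became the template for the rigidity theory of quotient structures, which is surveyed in \cite{FGVV}.

\subsection{Automorphisms in Cohen Models}
The most basic models in which CH fails are obtained by adding Cohen reals. Rudin's method does not simply carry over to them, since a recursion of length greater than $\omega_1$ can be stopped by a gap. Shelah and Stepr\=ans overcame this for $\aleph_2$ Cohen reals added to a model of CH \cite{SS89}. The strongest result we know is due to Brian and Dow \cite{BD26}. They treat $\kappa<\aleph_\omega$ Cohen reals over a model of CH. They also treat $\kappa\geq\aleph_\omega$ if the ground model has long enough \emph{sage Davies trees}, as it does under the singular cardinals hypothesis and suitable square principles.

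This leaves the general problem. \emph{Does every Cohen extension, by any number of reals and over any ground model, contain a non-trivial automorphism of $\cP(\omega)/\Fin$?} We show that it does.

Less is known about the algebras $\cP(\lambda)/[\lambda]^{<\mu}$ for uncountable $\lambda$, which were studied by Larson and McKenney \cite{LM16}. Automorphisms whose non-triviality is not confined to a countable set have been constructed for $\lambda=\omega_1$ \cite{SS18}, and for $\mu=\lambda$ inaccessible with $2^\lambda=\lambda^+$ \cite{KLS24,KS24}. We obtain them for every pair $\mu\leq\lambda$, including singular cardinals.

\subsection{New Automorphisms via Filter Quotients}
Our starting point is Rasekh's construction of non-standard models of homotopy type theory \cite{Ras25}. It rests on the observation that a filter quotient retains the elementary structure of a category, while its internal natural numbers outgrow the external ones. The algebra $\cP(\omega)/\Fin$ is the algebra of subterminal objects in such a quotient, the filter product of the category of sets along the cofinite filter. Instead of building an automorphism of the algebra by recursion, we look for a symmetry of the whole category. The gap between the two kinds of natural numbers provides one:
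\begin{equation}\label{slogan}
\parbox{0.8\textwidth}{\textbf{\emph{No forcing condition mentions a non-standard position of a Cohen real. Changing the real at such a position is therefore a symmetry of the filter product.}}}
\end{equation}
On subterminal objects this symmetry has a short description. Let $c$ be the Cohen real, and let $c_n$ be $c$ with its $n$-th bit changed. A set $b\subseteq\omega$ with name $\dot b$ is sent to
\[
T(b)=\{n : n\in\dot b^{\,c_n}\}.
\]
We turn \eqref{slogan} into a proof in three steps.
\begin{enumerate}[leftmargin=*]
\item Notation \ref{not:properties} isolates the properties of a forcing extension that are needed.
\item Theorem \ref{thm:twist} derives from them an automorphism of the filter product.
\item Theorem \ref{thm:main} shows that in Cohen and Hechler extensions the resulting automorphisms of Boolean algebras are nowhere trivial.
\end{enumerate}
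Altering the image of a generic filter inside an ultrapower is a familiar device in large cardinal theory, going back to Woodin \cite{Cum10}. In that setting it is known that distinct normal measures can consistently have the same ultrapower; see \cite{Gol24}. Our construction is a relative of that device for the cofinite filter, and it needs no large cardinals.

\subsection{New Automorphisms and Their Implications}
Since our automorphisms act on entire categories, they have consequences beyond Boolean algebras.
\begin{enumerate}[leftmargin=*]
\item Non-isomorphic ultrafilters on $\omega$ can have isomorphic ultrapowers of the category of sets, and can give the same non-standard model of homotopy type theory (Corollary \ref{cor:ultrapowers}). In the constructible universe the ultrapower of the category of sets does determine the ultrafilter (Proposition \ref{prop:L}).
\item The question whether a tripos over $\Set$ is determined by its topos goes back to Hyland, Johnstone and Pitts \cite{HJP80}. Frey and Streicher gave counterexamples for a weakened notion of tripos and left the original notion open \cite{FS21}. We show that the answer is consistently negative (Corollary \ref{cor:triposes}).
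\item A bound of Shelah and Stepr\=ans on the size of the non-trivial part of an automorphism of $\cP(\lambda)/\Fin$ is attained in Cohen models (Example \ref{ex:sharp}).
\end{enumerate}

\section{Automorphisms of Filter Quotients}
This section fixes the terminology and states the results. The main proofs are given in Section \ref{sec:proofs}.

\subsection{Filter Quotients and Forcing}

\begin{definition}
Let $\Psi$ be a filter on a set $I$ and $\cC$ a category. The \emph{filter product} $\prod_\Psi\cC$ is the filter quotient of $\cC^I$ by $\Psi$. Its objects and morphisms are families of objects and morphisms of $\cC$, indexed by a member of $\Psi$. Two families are identified if they agree on a member of $\Psi$.
\end{definition}

It is more common to identify only morphisms. Identifying objects as well gives an equivalent category.

\begin{example}\label{ex:products}
The category $\prod_\Psi\Set$ is an elementary topos, the projection from $\Set^I$ is a logical functor, and the subterminal objects form the algebra $\cP(I)/\Psi$ \cite[Section V.9]{MM94}. In particular, a structure in $\prod_\Psi\Set$ satisfies a higher-order sentence if and only if its components do so on a member of $\Psi$. The category $\prod_\Psi\sSet$, with the componentwise Kan model structure, models homotopy type theory \cite{Ras25}.
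\end{example}

\begin{notation}
Let $\mu\leq\lambda$ be infinite cardinals. A set is \emph{small} if it has size less than $\mu$. A statement holds for \emph{almost all} $\alpha<\lambda$ if the exceptions form a small set. We write $\Phi(\lambda,\mu)$ for the filter of complements of small subsets of $\lambda$, and
\[
B(\lambda,\mu)=\cP(\lambda)/[\lambda]^{<\mu}.
\]
Thus $B(\omega,\omega)=\cP(\omega)/\Fin$. The \emph{germ} $[x]$ of a $\lambda$-sequence $x$ is its class modulo agreement at almost all indices. We identify subsets of $\lambda$ with their characteristic sequences.
\end{notation}

\begin{definition}
Let $S\subseteq\lambda$ be a set that is not small. An automorphism $\Theta$ of $B(\lambda,\mu)$ is \emph{trivial on $S$} if there is a function $\pi\colon S\to\lambda$ with
\[
\Theta[b]\wedge[S]=[\pi^{-1}(b)]\qquad\text{for all }b\subseteq\lambda.
\]
It is \emph{nowhere trivial} if it is trivial on no such $S$.
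\end{definition}

We do not require $\pi$ to be injective. So a nowhere trivial automorphism is not induced by a bijection, even after restriction below a non-zero element.

From now on $W$ is a model of ZFC, $\bP\in W$ is a forcing, $G$ is $\bP$-generic over $W$, and $V=W[G]$. Cardinalities are computed in $V$ unless stated otherwise. Our reference for forcing is \cite{Kun80}.

\begin{notation}\label{not:properties}
Let $\tau=(\tau_\alpha)_{\alpha<\lambda}\in W$ be a sequence of automorphisms of $\bP$. We consider the following properties.
\begin{itemize}[leftmargin=*]
\item \textbf{INV}: Every $\tau_\alpha$ is an \textbf{inv}olution.
\item \textbf{APP}: The filters $\tau_\alpha[G]$ \textbf{app}roach $G$, meaning that every $p\in G$ lies in $\tau_\alpha[G]$ for almost all $\alpha$.
\item \textbf{COV}: Every small subset of $\lambda$ in $V$ is \textbf{cov}ered by a small set in $W$.
\end{itemize}
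\end{notation}

Each $\tau_\alpha[G]$ is again generic, and $W[\tau_\alpha[G]]=V$. This allows the following definition.

\begin{definition}\label{def:twist}
Let $x\in V$ be a $\lambda$-sequence. Choose a name $\dot x\in W$ that is forced to be a $\lambda$-sequence and satisfies $\dot x^G=x$. The \emph{twist} of $x$ by $\tau$ is the sequence with entries
\[
(T_\tau x)_\alpha=\big(\dot x^{\,\tau_\alpha[G]}\big)_\alpha.
\]
\end{definition}

\subsection{Cohen Reals Give Automorphisms}
The first theorem is the precise form of \eqref{slogan}. Here \emph{definable} means definable in $V$ with parameters from $W$.

\begin{theorem}\label{thm:twist}
Assume \textbf{INV}, \textbf{APP} and \textbf{COV}.
\begin{enumerate}[leftmargin=*]
\item The germ of $T_\tau x$ depends only on the germ of $x$. The resulting operation $T_\tau$ on germs is an involution and fixes the germ of every sequence in $W$.
\item For every definable relation $R$ and all $\lambda$-sequences $x^1,\dots,x^k$,
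\[
T_\tau\big[\{\alpha : R(x^1_\alpha,\dots,x^k_\alpha)\}\big]=\big[\{\alpha : R((T_\tau x^1)_\alpha,\dots,(T_\tau x^k)_\alpha)\}\big].
\]
In particular, $T_\tau$ restricts to an automorphism of $B(\lambda,\mu)$.
\item Let $\cC$ be a definable category. Let $\Psi\supseteq\Phi(\lambda,\mu)$ be a filter on $\lambda$, and $T_\tau\Psi$ its image under this automorphism. Then $T_\tau$ induces an isomorphism
\[
\textstyle\prod_\Psi\cC\;\cong\;\prod_{T_\tau\Psi}\cC,
\]
which respects every class of morphisms defined componentwise by a definable class in $\cC$. For $\Psi=\Phi(\lambda,\mu)$ it is an automorphism.
\end{enumerate}
\end{theorem}

As usual, germs are made into sets by Scott's trick, and $W$ is available as a class of $V$. Neither point matters for $B(\lambda,\mu)$, which involves only a set of names.

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $W$ be any model of ZFC, and let $V$ be its extension by a forcing from the first column of the table. Then, in $V$, each algebra in the second column has at least as many nowhere trivial automorphisms as the third column indicates.
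\begin{center}\upshape\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Forcing} & \textbf{Algebras} & \textbf{Number}\\ \hline
$\kappa\geq\omega$ Cohen reals & $\cP(\omega)/\Fin$ & $2^\kappa$\\ \hline
$\kappa\geq\omega$ Cohen reals & $B(\lambda,\mu)$ for all $\omega\leq\mu\leq\lambda\leq\kappa$ & $2^\kappa$\\ \hline
One Cohen subset of a regular & $B(\lambda,\lambda)$ & $2^\lambda$\\
cardinal $\lambda=\lambda^{<\lambda}$ & & \\ \hline
Finite support iteration of Hechler & $\cP(\omega)/\Fin$ & $1$\\
forcing, of uncountable cofinality & & \\ \hline
\end{tabular}
\end{center}
These automorphisms have the form $T_\tau$. In the first three rows, together with the identity they form a group that acts freely on the ultrafilters of the algebra.
\end{theorem}

Adding one Cohen real is the same as adding $\omega$ of them. So the first row answers the problem from the introduction.

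\begin{corollary}
Every extension by one or more Cohen reals contains a nowhere trivial automorphism of $\cP(\omega)/\Fin$. If $\kappa$ Cohen reals are added and $\kappa^{\aleph_0}=\kappa$ in the ground model, then there are $2^\fc$ of them, the largest possible number.
\end{corollary}

\begin{example}
Suppose that all automorphisms of $\cP(\omega)/\Fin$ are trivial in $W$, for instance because $W$ satisfies the proper forcing axiom. A single Cohen real destroys this property. At the other extreme, if $W$ satisfies GCH, then the third row shows that nowhere trivial automorphisms of $\cP(\lambda)/[\lambda]^{<\lambda}$ are consistent with GCH for any given regular $\lambda$.
\end{example}

\begin{example}\label{ex:sharp}
If $\lambda>\fc$ lies below the first inaccessible cardinal, then every automorphism of $\cP(\lambda)/\Fin$ is trivial on the complement of a set of size $\fc$ \cite{SS16}. Add $\kappa=\kappa^{\aleph_0}$ Cohen reals, so that $\fc=\kappa$. Take a nowhere trivial automorphism of $\cP(\fc)/\Fin$ and extend it by the identity on $\lambda\setminus\fc$. The result is not trivial on the complement of any set of size less than $\fc$. Hence the bound is optimal in all these models.
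\end{example}

We turn to the categories themselves. For an ultrafilter $\cU$ on $\omega$ and $\pi\colon\omega\to\omega$, write $\pi_*\cU=\{A:\pi^{-1}(A)\in\cU\}$. We use the standard fact that two ultrafilters on $\omega$ are isomorphic if and only if each is such an image of the other.

\begin{corollary}\label{cor:ultrapowers}
Add $\kappa=\kappa^{\aleph_0}$ Cohen reals to any model. In the extension, for every non-principal ultrafilter $\cU$ on $\omega$ there are $2^\fc$ pairwise non-isomorphic ultrafilters $\cU'$ on $\omega$ such that
\[
\textstyle\prod_{\cU'}\Set\cong\prod_\cU\Set\qquad\text{and}\qquad\prod_{\cU'}\sSet\cong\prod_\cU\sSet,
\]
the latter as model categories.
\end{corollary}

\begin{proof}
The group from Theorem \ref{thm:main} acts freely, so the orbit of $\cU$ has size $2^\kappa=2^\fc$. Each isomorphism class of ultrafilters has size at most $\fc$, so the orbit meets $2^\fc$ classes. Now apply Theorem \ref{thm:twist}(3), noting that the three classes of the Kan model structure are definable.
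\end{proof}

An ultrafilter $\cU$ on $\omega$ defines a tripos $\mathbf P_\cU$ over $\Set$. It sends a set $I$ to the Boolean algebra $\cP(I)^\omega/\cU$, with reindexing by preimages. This is the tripos associated with the locale $\cP(\omega)$ and the filter $\cU$, and its topos is equivalent to $\prod_\cU\Set$ \cite{HJP80}.

\begin{corollary}\label{cor:triposes}
In the models of Corollary \ref{cor:ultrapowers} there are $2^\fc$ pairwise inequivalent triposes over $\Set$ whose toposes are all equivalent.
\end{corollary}

\begin{proof}
Suppose that $\mathbf P_\cU$ and $\mathbf P_{\cU'}$ are equivalent. Then there are isomorphisms $\theta_I\colon\mathbf P_\cU(I)\to\mathbf P_{\cU'}(I)$, natural in $I$. They commute with the left adjoints $\exists_f$ of reindexing. Hence they preserve equality predicates, and also the constant predicate $[A]=\exists_{A\hookrightarrow\omega}\top$ of every $A\subseteq\omega$.

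Let $\iota\in\mathbf P_\cU(\omega)$ be the class of the sequence $(\{n\})_n$. It satisfies the statement that exactly one element belongs to it, and therefore so does $\theta_\omega(\iota)$. Thus $\theta_\omega(\iota)$ is the class of $(\{\pi(n)\})_n$ for some $\pi\colon\omega\to\omega$, and
\[
A\in\cU\iff\iota\leq[A]\iff\theta_\omega(\iota)\leq[A]\iff\pi^{-1}(A)\in\cU'.
\]
So $\cU=\pi_*\cU'$, and by symmetry $\cU$ and $\cU'$ are isomorphic. The claim now follows from Corollary \ref{cor:ultrapowers}.
\end{proof}

Some hypothesis on the universe is needed for these examples.

\begin{proposition}\label{prop:L}
Assume the axiom of constructibility. If $\cU$ and $\cU'$ are ultrafilters on $\omega$ and the categories $\prod_\cU\Set$ and $\prod_{\cU'}\Set$ are equivalent, then $\cU$ and $\cU'$ are isomorphic.
\end{proposition}

Comparing $L$ with its extension by $\aleph_1$ Cohen reals gives the following.

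\begin{corollary}
The statement that every ultrafilter $\cU$ on $\omega$ is determined up to isomorphism by the category $\prod_\cU\Set$ is independent of $\mathrm{ZFC}+\mathrm{GCH}$.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} is a complete answer for Cohen extensions, whereas Corollary \ref{cor:triposes} is a consistency result. It shows that ZFC cannot prove that triposes over $\Set$ are determined by their toposes. We do not know whether ZFC proves the existence of a counterexample of some other kind. Our toposes are not cocomplete, so they also do not bear on the special case of that question concerning localic toposes.
\end{remark}

\section{Technical Lemmas and Proofs}\label{sec:proofs}
We first establish the formal properties of twisting and a criterion for nowhere triviality. We then treat Cohen and Hechler forcing separately, and assemble the proofs in Subsection \ref{subsec:proofs}.

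\subsection{Twisting Germs}
In this subsection we assume \textbf{COV}. All names are forced to be $\lambda$-sequences. The first lemma is the point at which passing to the filter quotient is essential.

\begin{lemma}\label{lemma:names}
Let $\tau$ satisfy \textbf{APP}. If $\dot x^G$ and $\dot y^G$ have the same germ, then
\[
\big(\dot x^{\,\tau_\alpha[G]}\big)_\alpha=\big(\dot y^{\,\tau_\alpha[G]}\big)_\alpha\qquad\text{for almost all }\alpha.
\]
\end{lemma}

\begin{proof}
By \textbf{COV} there is a small set $Z\in W$ outside of which $\dot x^G$ and $\dot y^G$ agree. Some $p\in G$ forces that $\dot x$ and $\dot y$ agree outside $Z$. By \textbf{APP}, almost all $\alpha$ satisfy both $p\in\tau_\alpha[G]$ and $\alpha\notin Z$. For such $\alpha$, evaluate the two names at the generic filter $\tau_\alpha[G]$ and take the entry with index $\alpha$.
\end{proof}

So $T_\tau$ is well defined on germs, and we may compute it with any convenient name.

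\begin{lemma}\label{lemma:composition}
Let $\sigma$ and $\tau$ satisfy \textbf{APP}, and let $x=\dot x^G$. Then $T_\sigma T_\tau[x]$ is the germ of the sequence
\[
\alpha\longmapsto\big(\dot x^{\,\tau_\alpha\sigma_\alpha[G]}\big)_\alpha.
\]
\end{lemma}

\begin{proof}
For a generic filter $H$, the sequence $\alpha\mapsto(\dot x^{\,\tau_\alpha[H]})_\alpha$ is defined in $W[H]$ from $H$, $\dot x$ and $\tau$, uniformly in $H$. By the maximal principle there is a name $\dot y\in W$ that is forced to denote it. Then $\dot y^G=T_\tau x$, so by Lemma \ref{lemma:names} we may use $\dot y$ to compute $T_\sigma T_\tau[x]$. Taking $H=\sigma_\alpha[G]$ gives $(\dot y^{\,\sigma_\alpha[G]})_\alpha=(\dot x^{\,\tau_\alpha\sigma_\alpha[G]})_\alpha$.
\end{proof}

The next lemma does not involve forcing.

\begin{lemma}\label{lemma:criterion}
An automorphism $\Theta$ of $B(\lambda,\mu)$ is nowhere trivial if it has the following two properties.
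\begin{enumerate}[leftmargin=*]
\item There is a set $c\subseteq\lambda$ with $\Theta[c]=[\lambda\setminus c]$.
\item For every $S\subseteq\lambda$ of size $\mu$ and every $\pi\colon S\to\lambda$ without fixed points, there is a set $A\subseteq\lambda$ such that $\Theta[A]=[A]$ and $\{\alpha\in S\cap A:\pi(\alpha)\notin A\}$ has size $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\pi$ witnesses triviality on $S$. Its restriction to any subset of $S$ that is not small witnesses triviality there.

If $\pi$ moves at least $\mu$ points, shrink $S$ to a set of $\mu$ such points and choose $A$ as in (2). Then $[A\cap S]=\Theta[A]\wedge[S]=[\pi^{-1}(A)]$, which contradicts the choice of $A$.

Otherwise $\pi$ is the identity on almost all of $S$. Then $[S\setminus c]=\Theta[c]\wedge[S]=[S\cap c]$. So $S$ is small, again a contradiction.
\end{proof}

\subsection{Cohen Forcing}
We treat the first three rows of Theorem \ref{thm:main} together. In $W$, fix infinite cardinals
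\[
\nu\leq\mu\leq\lambda\leq\kappa\qquad\text{with $\nu$ regular,}\quad\nu^{<\nu}=\nu,\quad\mu^{<\nu}=\mu.
\]
For $\nu=\omega$ the last three conditions are automatic. For a set $D\in W$, let $\Fn(D,2,\nu)$ be the poset in $W$ of partial functions from $D$ to $2$ of size less than $\nu$. Put
\[
\bP=\Fn(\kappa\times\lambda,2,\nu).
\]
This forcing is ${<}\nu$-closed and has the $\nu^+$-chain condition. Hence it preserves cardinals, and counting nice names shows that it preserves the value of $2^\kappa$ \cite[Chapter VII]{Kun80}.

It also satisfies \textbf{COV}. Indeed, by closure a set of ordinals of size less than $\nu$ lies in $W$. By the chain condition, a set of ordinals of size $\theta\geq\nu$ is covered by a set in $W$ of size $\theta$.

The following lemma says that ground model sets detect every function that moves many points.

\begin{lemma}\label{lemma:separation}
In $V$, let $S\subseteq\lambda$ have size $\mu$ and let $\pi\colon S\to\lambda$ have no fixed points. Then there is a set $A\subseteq\lambda$ in $W$ such that
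\[
E_A=\{\alpha\in S\cap A:\pi(\alpha)\notin A\}
\]
has size $\mu$.
\end{lemma}

\begin{proof}
Suppose that $E_A$ is small for every $A\subseteq\lambda$ in $W$. Then $\pi^{-1}(Z)$ is small for every small $Z\subseteq\lambda$ in $W$, because $\pi^{-1}(Z)\subseteq Z\cup E_{\lambda\setminus Z}$.

We first reduce the size of the forcing. An enumeration of the graph of $\pi$ has a name built from $\mu$ antichains, each of size at most $\nu$. So there is a set $D\subseteq\kappa\times\lambda$ in $W$, of size $\mu$, such that $\pi\in W[H]$, where $H=G\cap\bQ$ and $\bQ=\Fn(D,2,\nu)$. The poset $\bQ$ has size $\mu^{<\nu}=\mu$, and $W[H]$ has the same cardinals as $W$ and $V$.

Choose $\bQ$-names $\dot S$ and $\dot\pi$ for $S$ and $\pi$, and let $\dot E_A$ be the corresponding names for the sets $E_A$. Choose $p\in H$ forcing the hypotheses of the lemma and the two smallness statements from the first paragraph.

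Work in $W$. List the conditions of $\bQ$ below $p$ as $(p_\xi)_{\xi<\mu}$, with each condition occurring $\mu$ times. By recursion on $\xi<\mu$, choose $q_\xi\leq p_\xi$ and distinct ordinals $\alpha_\xi,\beta_\xi$ outside the set
\[
Z_\xi=\{\alpha_\zeta,\beta_\zeta:\zeta<\xi\}
\]
such that $q_\xi$ forces $\alpha_\xi\in\dot S$ and $\dot\pi(\alpha_\xi)=\beta_\xi$. This is possible because $Z_\xi$ is small, so $p$ forces that $\dot S$ is not contained in $Z_\xi\cup\dot\pi^{-1}(Z_\xi)$. Let $A=\{\alpha_\xi:\xi<\mu\}$. No $\beta_\xi$ lies in $A$, and therefore $q_\xi$ forces $\alpha_\xi\in\dot E_A$.

Since $A\in W$, the set $E_A$ is small. By \textbf{COV} it is contained in a small set $Y\in W$, and some $p'\leq p$ in $H$ forces $\dot E_A\subseteq Y$. We have $p_\xi=p'$ for $\mu$ many $\xi$, and the $\alpha_\xi$ are distinct. So there is a $\xi$ with $p_\xi=p'$ and $\alpha_\xi\notin Y$. But $q_\xi\leq p'$ forces $\alpha_\xi\in\dot E_A\subseteq Y$, a contradiction.
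\end{proof}

For $X\subseteq\kappa$ in $W$ and $\alpha<\lambda$, let $\tau^X_\alpha$ be the automorphism of $\bP$ that exchanges the values $0$ and $1$ at all coordinates in $X\times\{\alpha\}$. The sequence $\tau^X$ lies in $W$ and satisfies \textbf{INV}. A condition meets fewer than $\nu\leq\mu$ of the columns $\kappa\times\{\alpha\}$, and it is fixed by $\tau^X_\alpha$ for all other $\alpha$. So $\tau^X$ satisfies \textbf{APP}. We write $T_X$ for $T_{\tau^X}$.

\begin{proposition}\label{prop:cohen}
The maps $T_X$ define an action of the group $(\cP(\kappa)\cap W,\triangle)$ on $B(\lambda,\mu)$. For $X\neq\emptyset$, the automorphism $T_X$ is nowhere trivial and fixes no ultrafilter of $B(\lambda,\mu)$.
\end{proposition}

\begin{proof}
Each $T_X$ is an automorphism by Theorem \ref{thm:twist}, which is proved in Subsection \ref{subsec:proofs} from Lemmas \ref{lemma:names} and \ref{lemma:composition} alone. Since $\tau^X_\alpha\tau^Y_\alpha=\tau^{X\triangle Y}_\alpha$, Lemma \ref{lemma:composition} gives $T_XT_Y=T_{X\triangle Y}$.

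Let $\xi\in X$, and let $\dot c$ be the canonical name for
\[
c=\{\alpha<\lambda:({\textstyle\bigcup}G)(\xi,\alpha)=1\}.
\]
For every $\alpha$, we have $\alpha\in\dot c^{\,\tau^X_\alpha[G]}$ if and only if $\alpha\notin c$. Thus $T_X[c]=[\lambda\setminus c]$. It follows that $T_X$ fixes no ultrafilter, and that condition (1) of Lemma \ref{lemma:criterion} holds. Condition (2) follows from Lemma \ref{lemma:separation}, because $T_X$ fixes the germs of sets in $W$.
\end{proof}

\subsection{Hechler Forcing}
Here $\lambda=\mu=\omega$, so \textbf{COV} is automatic. The automorphisms will no longer fix each condition from some index on, which is why \textbf{APP} was formulated in terms of filters.

A Hechler condition is a pair $(s,f)\in\omega^{<\omega}\times\omega^\omega$. We have $(t,g)\leq(s,f)$ if $t$ extends $s$, $g\geq f$ pointwise, and $t(k)\geq f(k)$ for $|s|\leq k<|t|$. The generic real $d$ eventually dominates all ground model reals. The generic filter consists of the conditions $(s,f)$ with $s\subseteq d$ and $f(k)\leq d(k)$ for all $k\geq|s|$.

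Let $\bP$ be the finite support iteration of Hechler forcing of length $\delta$, where $\delta$ has uncountable cofinality. Let $(d_\gamma)_{\gamma<\delta}$ be the generic reals. By the countable chain condition, every real of $V$ lies in $W[G\rest\gamma]$ for some $\gamma<\delta$.

At stage $0$ we use the dense set of conditions $(s,f)$ in which $f$ takes only even values. For such a condition with $n<|s|$, let $\tau_n$ change the value $s(n)$ by the transposition $2j\leftrightarrow 2j+1$. For $n\geq|s|$, let $\tau_n$ fix the condition. Since $f(n)$ is even, this is an involutive automorphism.

Every later iterand is Hechler forcing as computed in the intermediate model, so its name is invariant under automorphisms of the earlier stages. Hence $\tau_n$ extends recursively to an involution of $\bP$, by setting $(\tau_np)(\gamma)=\tau_n(p(\gamma))$ for $\gamma>0$, with the usual action on names. The filter $\tau_n[G]$ gives the same intermediate models as $G$, and the same generic reals $d_\gamma$ for $\gamma>0$. In $d_0$ it changes the parity of the $n$-th value.

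\begin{lemma}\label{lemma:hechler}
The sequence $\tau=(\tau_n)_{n<\omega}$ satisfies \textbf{APP}.
\end{lemma}

\begin{proof}
We show by induction on $1\leq\gamma\leq\delta$ that every $p\in G\rest\gamma$ lies in $\tau_n[G]\rest\gamma$ for almost all $n$. For $\gamma=1$, the condition $(s,f)$ is fixed by $\tau_n$ for $n\geq|s|$. Limit stages follow because supports are finite.

Let $p\in G\rest(\gamma+1)$ with $\gamma\geq1$. Let $(s,f)$ be the value of the name $p(\gamma)$ at $G\rest\gamma$, and $(s_n,f_n)$ its value at $\tau_n[G]\rest\gamma$. The stem $s$, and each single value $f(k)$, is decided by a condition in $G\rest\gamma$. By the induction hypothesis, $s_n=s$ for almost all $n$, and for each $k$ we have $f_n(k)=f(k)$ for almost all $n$. Consequently
\[
F(k)=\max_n f_n(k)
\]
is finite for every $k$. The function $F$ lies in $W[G\rest\gamma]$, so there is a $k_0$ with $F(k)\leq d_\gamma(k)$ for all $k\geq k_0$.

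For almost all $n$ we have $p\rest\gamma\in\tau_n[G]\rest\gamma$, $s_n=s$, and $f_n\rest k_0=f\rest k_0$. For these $n$ we get $s_n\subseteq d_\gamma$ and $f_n(k)\leq d_\gamma(k)$ for all $k\geq|s_n|$. So $(s_n,f_n)$ lies in the generic filter determined by $d_\gamma$, and $p\in\tau_n[G]\rest(\gamma+1)$.
\end{proof}

\begin{proposition}\label{prop:hechler}
The automorphism $T_\tau$ of $\cP(\omega)/\Fin$ is nowhere trivial.
\end{proposition}

\begin{proof}
Let $e_\gamma=\{n:d_\gamma(n)\text{ is odd}\}$. Computing with the canonical names gives $T_\tau[e_0]=[\omega\setminus e_0]$, and $T_\tau[e_\gamma]=[e_\gamma]$ for $\gamma>0$. The first equation is condition (1) of Lemma \ref{lemma:criterion}.

For condition (2), let $S$ be infinite and let $\pi\colon S\to\omega$ have no fixed points. If $\pi$ takes some value $m$ infinitely often, then $A=\omega\setminus\{m\}$ works. Otherwise $\pi$ is finite-to-one. Choose $\gamma>0$ with $\pi\in W[G\rest\gamma]$. Given a Hechler condition in that model, there are arbitrarily large $n\in S$ such that both $n$ and $\pi(n)$ lie beyond its stem. We can then extend the stem with an odd value at $n$ and an even value at $\pi(n)$. By genericity, infinitely many $n\in S$ satisfy $n\in e_\gamma$ and $\pi(n)\notin e_\gamma$. So $A=e_\gamma$ works.
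\end{proof}

\subsection{The Proofs}\label{subsec:proofs}
It remains to prove the two theorems and Proposition \ref{prop:L}.

\begin{proof}[Proof of Theorem \ref{thm:twist}]
(1) The operation is well defined by Lemma \ref{lemma:names}. It is an involution by Lemma \ref{lemma:composition} and \textbf{INV}. For $x\in W$, using the check name gives $T_\tau x=x$.

(2) Choose names $\dot x^1,\dots,\dot x^k$. Let $\dot b$ be a name that is forced to denote the set $\{\alpha:R(\dot x^1_\alpha,\dots,\dot x^k_\alpha)\}$, where the formula defining $R$ is interpreted in the generic extension. For every $\alpha$, the extension $W[\tau_\alpha[G]]$ is $V$ itself, so this formula still defines $R$ there. Hence
\[
\alpha\in\dot b^{\,\tau_\alpha[G]}\iff R\big((T_\tau x^1)_\alpha,\dots,(T_\tau x^k)_\alpha\big).
\]
This is the required identity. Applied to the relations ``$x=1$ and $y=1$'' and ``$x\neq1$'', it shows that $T_\tau$ preserves meets and complements in $B(\lambda,\mu)$. Being an involution, $T_\tau$ is an automorphism.

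(3) By (2), a definable relation holds of given sequences on a member of $\Psi$ if and only if it holds of their twists on a member of $T_\tau\Psi$. Apply this to equality, and to the relations of being an object, a morphism with given source and target, an identity, and a composite. We obtain a functor $\prod_\Psi\cC\to\prod_{T_\tau\Psi}\cC$, whose inverse is again induced by $T_\tau$. The same argument applies to membership in a definable class of morphisms. Finally, $T_\tau$ fixes the top element of $B(\lambda,\mu)$, so it fixes the filter $\Phi(\lambda,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every infinite $\lambda\leq\kappa$, the forcing that adds $\kappa$ Cohen reals is isomorphic in $W$ to $\Fn(\kappa\times\lambda,2,\omega)$. So the first two rows follow from Proposition \ref{prop:cohen} with $\nu=\omega$. The third row is the case $\nu=\mu=\lambda=\kappa$. In each case the group has size $(2^\kappa)^W=(2^\kappa)^V$, and it acts freely on ultrafilters. In particular, distinct group elements give distinct automorphisms. The last row follows from Lemma \ref{lemma:hechler} and Proposition \ref{prop:hechler}.
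\end{proof}

The final proof is the Skolem hull argument familiar from Kunen's work on embeddings of $L$. The facts about $L$ that it uses can be found in \cite[Chapters 13, 17 and 18]{Jec03}.

\begin{proof}[Proof of Proposition \ref{prop:L}]
Call a cardinal \emph{good} if it is a limit cardinal of cofinality $\omega_1$. Since GCH holds, a good cardinal $\eta$ satisfies $\eta^{\aleph_0}=\eta$, and $|\alpha|^{\aleph_0}<\eta$ for $\alpha<\eta$. Every $\omega$-sequence in $\eta$ is bounded. Fix a good $\theta$ with $\theta=\aleph_\theta$, so that there are $\theta$ good cardinals below it.

There is a sentence whose well-founded extensional models are, up to isomorphism, exactly the structures $(L_\delta,\in)$ with $\delta$ a limit ordinal. An equivalence of toposes preserves the truth of higher-order sentences, including well-foundedness. By Example \ref{ex:products}, the given equivalence therefore sends the constant family $(L_\theta,\in)$ to an object isomorphic to a family $(L_{h(n)},\in)_n$. On global elements we obtain an isomorphism of ultraproducts
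\[
k\colon L_\theta^{\,\omega}/\cU\longrightarrow\Big(\prod_nL_{h(n)}\Big)\Big/\cU'.
\]
The ordinals on the left form a linear order of size $\theta$ in which every element has fewer than $\theta$ predecessors. If $h(n)<\theta$ on a member of $\cU'$, the ordinals on the right would have size less than $\theta$. If $h(n)>\theta$ on a member of $\cU'$, one of them would have at least $\theta$ predecessors. So we may assume $h(n)=\theta$ for all $n$.

Let $j$ and $j'$ be the diagonal embeddings of $L_\theta$ into the two ultrapowers, and let
\[
H=\{x\in L_\theta:k(j(x))=j'(x)\}.
\]
For good $\eta<\theta$, each of $j(\eta)$ and $j'(\eta)$ is the least ordinal of its ultrapower with at least $\eta$ predecessors. Hence $\eta\in H$, and $H$ has size $\theta$. The set $H$ is closed under the definable Skolem functions of $L_\theta$, so it is an elementary substructure. By condensation its transitive collapse is $L_\theta$.

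The inverse of the collapse is an elementary embedding $e\colon L_\theta\to L_\theta$ with image $H$. Suppose it has a critical point $\rho$. All subsets of $\rho$, and all sequences of such subsets of length less than $\rho$, lie in $L_\theta$. Then $\{A\subseteq\rho:\rho\in e(A)\}$ witnesses that $\rho$ is measurable, which contradicts Scott's theorem. So $H$ contains all ordinals below $\theta$. Every element of $L_\theta$ is definable there from ordinals, and thus $H=L_\theta$.

In particular $k(j(\omega))=j'(\omega)$, so $k[\mathrm{id}]=[\pi]$ for some $\pi\colon\omega\to\omega$. For every $A\subseteq\omega$,
\[
A\in\cU\iff[\mathrm{id}]\in j(A)\iff[\pi]\in j'(A)\iff\pi^{-1}(A)\in\cU'.
\]
Thus $\cU=\pi_*\cU'$. By symmetry, $\cU$ and $\cU'$ are isomorphic.
\end{proof}

\end{document}
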